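\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\tB}{\widetilde{\mathbf{B}}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}

\title[Uniform rigidity of inertial types]{Uniform rigidity of inertial types and its application to abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

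\begin{document}

\begin{abstract}
We prove that a de Rham representation of the Galois group of a $p$-adic field $K$ is semistable if it is congruent modulo $p^{n}$ to a semistable one, where $n$ depends only on $K$ and on the range of the Hodge--Tate weights. In particular, $n$ is independent of the dimension. We deduce that one torsion level $p^{n}$ detects semistable reduction for all abelian varieties over $K$. This gives a uniform answer to a question of Katz.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The reduction type of an abelian variety can be read from its torsion points. Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field of characteristic $p$. For an integer $N\geq 5$ prime to $p$, an abelian variety $A$ over $K$ is semistable if and only if $(g-1)^{2}$ kills $A[N]$ for every $g$ in the inertia group. This is the form given by Silverberg--Zarhin \cite{SZ96} to Raynaud's criterion \cite[IX, 4.7]{SGA7}. One level $N$ works for all abelian varieties, whatever their dimension.

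At the prime $p$, unramified modules are replaced by finite flat group schemes. Good reduction is equivalent to the existence of a $p$-divisible group over $\cO_{K}$ extending $A[p^{\infty}]$ (\cite[IX, \S5]{SGA7}), and semistable reduction to the existence of a log $p$-divisible group extending it (\cite{Kat23,BWZ23}). Katz asked for a criterion involving only a finite level $A[p^{n}]$ (see \cite{Con99} and the introduction of \cite{Bon04}). The known answers start from an extension $L/K$ over which $A$ acquires good or semistable reduction, and depend on its absolute ramification index $e_{L}$. Conrad \cite[Theorem 5.3]{Con99} treated small $e_{L}$. Bondarko \cite[Theorem A]{Bon04} gave a criterion for semistability at the level
\[
n=2\lfloor \log_{p}(pe_{L}/(p-1))\rfloor+v_{p}(e(L/K))+1.
\]
Liu \cite{Liu07a} gave a criterion for good reduction at a level depending on $e_{L}$ and $\dim A$, and in \cite{Liu07b} at a level depending only on $e_{L}$. The index $e_{L}$ is unbounded as $A$ varies. Thus these results leave open whether some level works for all abelian varieties over $K$, even for $K=\bQ_{p}$. In this paper, we prove that there is such a level.

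The result holds for all de Rham representations. A de Rham representation $V$ of $G_{K}$ is potentially semistable (\cite{Ber02}), and the inertia group $I_{K}$ acts on $D_{\mathrm{pst}}(V)$ through a finite quotient. This action is the \emph{inertial type} $\tau(V)$. It is trivial if and only if $V$ is semistable.

\begin{mainthm}[see Theorem \ref{main}]\label{thm1}
Let $L/K$ be a finite Galois extension and $h\geq 0$ be an integer. There is an integer $n=n(L/K,h)$ with the following property. Let $V$ and $V'$ be de Rham representations of $G_{K}$, of arbitrary dimensions, whose Hodge--Tate weights lie in a common interval of length $h$. Let $T\subset V$ and $T'\subset V'$ be stable lattices. Suppose that $V'$ is semistable over $L$ and that $T/p^{n}T$ is isomorphic to a subquotient of $T'$. Then $V$ is semistable over $L$, and $\tau(V)$ is isomorphic to a subrepresentation of $\tau(V')$.
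\end{mainthm}

No assumption is made on the extension over which $V$ becomes semistable. The case $L=K$ and $h=1$ gives the following application.

\begin{mainthm}[see Theorem \ref{abelian}]\label{thm2}
There is an integer $n(K)$ such that, for every $n\geq n(K)$ and every abelian variety $A$ over $K$, the following are equivalent.
\begin{enumerate}
\item $A$ has semistable reduction.
\item $A[p^{n}]$ extends to a log finite flat group scheme over $\cO_{K}$.
\end{enumerate}
In particular, if $A[p^{n}]$ extends to a finite flat group scheme over $\cO_{K}$, then $A$ is semistable.
\end{mainthm}

We outline the proof. The earlier criteria compare two integral models over $\cO_{L}$, and this comparison loses a power of $p$ which grows with $e_{L}$. We compare instead the $p$-adic differential equations which Berger \cite{Ber02} attaches to $V$ and $V'$. Using Breuil--Kisin modules and the Tate--Sen method, we show that both equations are defined on an annulus independent of $V$ and $V'$. On this annulus, the connection and the Frobenius structure of the equation of $V$ are close to constant matrices. It remains to exclude nontrivial local monodromy, which in large rank can have arbitrarily large order and arbitrarily small positive breaks. This is done by the following theorem.

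\begin{mainthm}[see Theorem \ref{rigidity}]\label{thm3}
Fix $a>0$, $b\geq pa$ and $c\geq 0$. There is a constant $\delta$ with the following property. Consider a differential module of any rank on the annulus $a\leq v(x)\leq b$, with a Frobenius structure for $x\mapsto x^{p}$. Suppose that, in some basis, its connection and Frobenius matrices are congruent modulo $p^{n}$ to constant matrices $N_{0}$ and $A_{0}$, where $v(N_{0})\geq 3$, $v(A_{0}^{\pm1})\geq -c$ and $n>\delta$. Then a change of basis congruent to $1$ modulo $p^{n-\delta}$ makes both matrices constant. In particular, the connection is unipotent.
\end{mainthm}

Theorem \ref{thm3} is proved by descent along the Kummer cover $x\mapsto x^{p}$. The connection provides a descent datum, and the descended module is the Frobenius antecedent of Christol--Dwork (\cite{CD94}, \cite[Chapter 10]{Ked10}). Gluing it to the given module extends the latter towards the origin, at a fixed cost in precision. Shrinking the annulus slightly then makes all terms with negative exponent smaller, because these exponents are at most $-1$. This gain grows geometrically as the process is repeated, while the cost stays the same. In the limit, we obtain a connection on a disc with a logarithmic pole, to which Dwork's trick applies.

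\begin{rem}
We do not give a formula for $n(L/K,h)$. Its dependence on $K$ and on $h$ cannot be removed (Remark \ref{sharp}). Among related results, Hoshi \cite{Hos09} proves an extension theorem for truncated Barsotti--Tate groups which is insensitive to tame base change. Colmez \cite{Col08b} relates the conductor of a de Rham representation to its radius of overconvergence; a bound for ramification breaks does not, however, bound $e_{L}$. Uniform annuli of definition for differential equations of bounded rank and ramification are studied in \cite{Bel26}.
\end{rem}

\subsection*{Notation and conventions}
\begin{itemize}
\item The residue field of $K$ is $k$. We put $F=W(k)[1/p]$, with Frobenius $\sigma$ and valuation $v$ such that $v(p)=1$. The case $p=2$ is allowed.
\item The cyclotomic character $\chi$ has Hodge--Tate weight $-1$. A $\bZ_{p}$-representation is always finite free.
\item The valuation of a matrix is the minimum of the valuations of its entries. Thus $v(XY)\geq v(X)+v(Y)$ for matrices of any size.
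\item Bases are row vectors. For a $\bZ_{p}$-representation $T$ and a $\bZ_{p}$-algebra $R$, we identify a basis of $T\otimes R$ with its matrix in a basis of $T$.
\item A sequence of matrices, possibly of varying size, is \emph{bounded} for a valuation if the valuations of its terms are bounded below. It is \emph{negligible} if they tend to $+\infty$. We write $X\approx Y$ if $X-Y$ is negligible.
\item In Sections 2 and 3, the field $k$ is algebraically closed.
\end{itemize}

\section{Kummer descent for Frobenius modules}

\subsection{Frobenius modules on annuli}

For $I=[a,b]\subset(0,\infty)$, let $\cO_{I}$ be the ring of Laurent series $\sum c_{j}x^{j}$ over $F$ which converge for $v(x)\in I$. For $s\in I$, we put
\[
v_{s}\Bigl(\sum c_{j}x^{j}\Bigr)=\min_{j}(v(c_{j})+js),\qquad v_{I}=\min_{s\in I}v_{s}=\min(v_{a},v_{b}).
\]
We write $v$ for $v_{I}$ when $I$ is clear. Let $\theta=x\,d/dx$, and let $\varphi_{0}\colon\cO_{pI}\to\cO_{I}$ be the continuous $\sigma$-semilinear ring map with $\varphi_{0}(x)=x^{p}$.

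For a matrix $X$ over $\cO_{I}$, write $X=X^{+}+X^{-}$, where the \emph{polar part} $X^{-}$ is the sum of the terms with negative exponent. We have $v(X^{+})=v_{a}(X^{+})$, and we put
\[
w(X)=v(X^{-})=v_{b}(X^{-}).
\]
Since $X^{+}Y^{+}$ has no polar part,
\begin{equation}\label{polar}
w(XY)\geq\min\bigl(w(X)+v(Y),\,v(X)+w(Y)\bigr).
\end{equation}
By the geometric series, $w(X^{-1})\geq w(X)$ if $v(X-1)>0$.

\begin{dfn}
Suppose that $b\geq pa$. A \emph{Frobenius module on $[a,b]$} is a finite free $\cO_{[a,b]}$-module $M$ with a derivation $\theta$ over $x\,d/dx$ and a horizontal isomorphism
\[
\Phi\colon\varphi_{0}^{*}(M|_{[pa,b]})\to M|_{[a,b/p]}.
\]
The \emph{matrices} $(G,A)$ of a basis $e$ are defined by $\theta e=eG$ and $\Phi(e)=eA$. They are defined on $[a,b]$ and $[a,b/p]$ respectively, and satisfy
\begin{equation}\label{horizontal}
\theta A+GA=pA\varphi_{0}(G).
\end{equation}
\end{dfn}

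\subsection{Extension towards the origin}

\begin{prop}\label{step}
Let $c\geq0$ and $A_{0}\in\GL_{d}(F)$ with $v(A_{0}^{\pm1})\geq-c$. Let $M$ be a Frobenius module on $[a,b]$ with a basis $e$ whose matrices satisfy
\begin{equation}\label{small}
v(G)\geq3,\qquad v(A-A_{0})\geq c+1,
\end{equation}
and $w(G),w(A)\geq n\geq5c+6$. Then $M$ extends to a Frobenius module on $[a,pb]$ with a basis $e'$, equal to $eB$ on $[a,b]$, whose matrices $(G',A')$ satisfy \eqref{small} and
\[
v(B-1),\quad v_{a}(G'-G),\quad v_{a}(A'-A),\quad w(G'),\quad w(A')\ \geq\ n-4c-3.
\]
\end{prop}

\begin{proof}
We first descend $M$ along $\varphi_{0}$. For a $p$-th root of unity $\zeta$, the operator
\[
\zeta^{*}=\sum_{j\geq0}(\zeta-1)^{j}\binom{\theta}{j}
\]
converges on $M\otimes_{F}F(\mu_{p})$ by Lemma \ref{taylor}. By the binomial identities, these operators define an action of $\mu_{p}$ which commutes with $\theta$ and is semilinear over $x\mapsto\zeta x$. Put
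\[
f=\frac1p\sum_{\zeta}\zeta^{*}e=eS.
\]
The matrix $S$ has coefficients in $F$. Comparing $G$ with $0$ and with $G^{+}$ in Lemma \ref{taylor}, we get $v(S-1)\geq1$ and $w(S)\geq n-2$. Thus $f$ is a $\mu_{p}$-invariant basis. A section of $M$ is invariant if and only if its coordinates in $f$ lie in the image of $\varphi_{0}$. Applying this to $\theta f$ gives
\[
S^{-1}GS+S^{-1}\theta S=p\varphi_{0}(G_{1})
\]
for a matrix $G_{1}$ on $[pa,pb]$, and $w(G_{1})\geq n-3$ by \eqref{polar}. Let $M_{1}$ be the differential module on $[pa,pb]$ with a basis $f_{1}$ such that $\theta f_{1}=f_{1}G_{1}$. The map $\Phi_{1}\colon\varphi_{0}^{*}M_{1}\to M$ sending $f_{1}$ to $f$ is a horizontal isomorphism.

Next we glue $M$ and $M_{1}$. We have $\theta\Phi=p\Phi\theta$ and $(1+z)^{p\theta}=((1+z)^{p})^{\theta}$. Both series converge at $z=\zeta-1$ by Lemma \ref{taylor}, so $\Phi(e)=fS^{-1}A$ is invariant. Hence
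\[
S^{-1}AA_{0}^{-1}=\varphi_{0}(Z)
\]
for a matrix $Z$ on $[pa,b]$ with $v(Z-1)\geq1$ and $w(Z)\geq n-c-2$. Put $A_{1}=\sigma^{-1}(A_{0})$. The isomorphism $M|_{[pa,b]}\to M_{1}|_{[pa,b]}$ given by $e\mapsto f_{1}ZA_{1}$ pulls back under $\varphi_{0}$ to $\Phi_{1}^{-1}\Phi$, so it is horizontal. Gluing along it gives a differential module on $[a,pb]$, on which $\Phi_{1}$ is a Frobenius structure extending $\Phi$.

By Lemma \ref{factor}, there is a matrix $\Omega=\Omega^{-}$ with $v_{b}(\Omega)\geq n-c-2$ such that $Z_{1}=Z(1+\Omega)$ has no polar part. Then $Z_{1}$ converges on $[pa,pb]$ and satisfies $v(Z_{1}-1)\geq1$ there. The matrix $B=1+A_{1}^{-1}\Omega A_{1}$ converges on $[a,b]$, and $v(B-1)\geq n-3c-2$. The bases $eB$ and $f_{1}Z_{1}A_{1}$ agree on $[pa,b]$, so they define a basis $e'$ on $[a,pb]$. Its matrices are
\begin{align*}
G'&=B^{-1}GB+B^{-1}\theta B &&\text{on }[a,b],\\
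G'&=A_{1}^{-1}(Z_{1}^{-1}G_{1}Z_{1}+Z_{1}^{-1}\theta Z_{1})A_{1} &&\text{on }[pa,pb],\\
A'&=B^{-1}A\varphi_{0}(B) &&\text{on }[a,b/p],\\
A'&=B^{-1}S\varphi_{0}(Z_{1})A_{0} &&\text{on }[a,b].
\end{align*}
The first and third formulas give $v_{a}(G'-G)\geq n-3c-2$ and $v_{a}(A'-A)\geq n-4c-2$. The second and fourth, with \eqref{polar}, give $w(G')\geq n-2c-3$ and $w(A')\geq n-4c-2$. Since $n-4c-3\geq\max(3,c+1)$, these four bounds imply \eqref{small} for $(G',A')$.
\end{proof}

\subsection{Rigidity of constant modules}

\begin{thm}\label{rigidity}
Let $a>0$, $b\geq pa$ and $c\geq0$. There is $\delta=\delta(a,b,c)>0$ with the following property. Let $M$ be a Frobenius module on $[a,b]$ with a basis $e$ and matrices $(G,A)$. Suppose that there are matrices $N_{0},A_{0}$ over $F$ and a number $n>\delta$ such that
\[
v(N_{0})\geq3,\qquad v(A_{0}^{\pm1})\geq-c,\qquad v(G-N_{0})\geq n,\qquad v(A-A_{0})\geq n.
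\]
Then $M$ has a basis $eB$ with $v(B-1)\geq n-\delta$ whose matrices are constant. Its connection matrix $N_{1}$ is nilpotent, and $v(N_{1}-N_{0})\geq n-\delta$.
\end{thm}

\begin{proof}
Put $b_{m}=(3/2)^{m}b$, and define
\[
n_{0}=n,\qquad n_{m+1}=n_{m}-4c-3+b_{m}/4.
\]
Then $n_{m}\to\infty$, and $n_{m}-4c-3\geq n-\delta_{1}$ for all $m$, where $\delta_{1}$ depends only on $b$ and $c$. We take $\delta\geq\delta_{1}+5c+6$.

Suppose that $M$ has been extended to $[a,b_{m}]$, with a basis satisfying \eqref{small} and $w(G),w(A)\geq n_{m}$. Apply Proposition \ref{step}, and restrict the result from $[a,pb_{m}]$ to $[a,b_{m+1}]$. Negative exponents are at most $-1$, so the restriction increases $w(G')$ by at least $(p-3/2)b_{m}$ and $w(A')$ by at least $(1-3/(2p))b_{m}$. Both numbers are at least $b_{m}/4$. Hence the induction continues with $n_{m+1}$.

Since $n_{m}\to\infty$, the bases converge on every interval $[a,b']$. The limit differs from $e$ on $[a,b]$ by a matrix $B_{\infty}$ with $v(B_{\infty}-1)\geq n-\delta_{1}$. Its matrices $(G_{\infty},A_{\infty})$ have no polar part, and
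\[
v_{a}(G_{\infty}-N_{0}),\ v_{a}(A_{\infty}-A_{0})\geq n-\delta_{1}.
\]

We now use Dwork's trick. The constant term $C$ of $A_{\infty}$ satisfies $v(C^{\pm1})\geq-c$. Put $Y_{0}=1$ and
\[
Y_{m}=A_{\infty}\varphi_{0}(A_{\infty})\cdots\varphi_{0}^{m-1}(A_{\infty})\cdot\bigl(C\sigma(C)\cdots\sigma^{m-1}(C)\bigr)^{-1}.
\]
As $A_{\infty}-C$ is divisible by $x$,
\[
v_{a}(Y_{m+1}-Y_{m})\geq n-\delta_{1}+(p^{m}-1)a-(2m+1)c.
\]
After enlarging $\delta$ in terms of $a,b,c$, we see that $Y_{m}$ converges to a matrix $Y$ of power series with $v_{a}(Y-1)\geq n-\delta$ and $A_{\infty}\varphi_{0}(Y)=YC$. Put $B=B_{\infty}Y$. The basis $eB$ has Frobenius matrix $C$. Its connection matrix $N_{1}$ is a power series satisfying $N_{1}C=pC\varphi_{0}(N_{1})$. A nonconstant term of lowest degree on the left could not occur on the right, so $N_{1}$ is constant. It is conjugate to $p\sigma(N_{1})$, hence nilpotent. The bound for $N_{1}-N_{0}$ follows from the bound for $B-1$.
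\end{proof}

\section{Uniformly overconvergent families}

\subsection{Review of period rings}

We refer to \cite{CC98,Ber02,Col08a} for the facts in this subsection. Let $\mathbf{C}^{\flat}$ be the tilt of a completed algebraic closure of $K$, with valuation $v^{\flat}$. Let $\tA^{r}$ be the ring of $z=\sum_{i\geq0}p^{i}[z_{i}]\in W(\mathbf{C}^{\flat})$ such that $i+rv^{\flat}(z_{i})\to\infty$. For $0<s\leq r$, put
\[
v_{s}(z)=\min_{i}(i+sv^{\flat}(z_{i})).
\]
This valuation is multiplicative and $G_{K}$-invariant, and $v_{s}(\varphi(z))=v_{ps}(z)$. From the definition,
\begin{equation}\label{convex}
v_{s}(z)\geq\frac{s}{r}\,v_{r}(z)+\Bigl(1-\frac{s}{r}\Bigr)m\qquad(z\in p^{m}\tA^{r},\ m\geq0).
\end{equation}
For a closed interval $I\subset(0,r]$, let $\tB^{I}$ be the completion of $\tA^{r}[1/p]$ for $\min_{s\in I}v_{s}$. It contains the ring $\tB^{+}_{\mathrm{rig}}$, and in particular $t=\log[\varepsilon]$. We extend $v_{s}$, for $s\in I$, to its fraction field.

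Let $K'/K$ be a finite extension and $H_{K'}=\Gal(\overline{K}/K'(\mu_{p^{\infty}}))$. Let $\bA_{K'}\subset W(\mathbf{C}^{\flat})$ be the coefficient ring of cyclotomic $(\varphi,\Gamma)$-modules, and put $\bA_{K'}^{r}=\bA_{K'}\cap\tA^{r}$. We write $D^{\dagger}(T)$ for the overconvergent $(\varphi,\Gamma)$-module of a $\bZ_{p}$-representation $T$ of $G_{K'}$. Choose an overconvergent lift $x\in\bA_{K'}$ of a uniformizer $\overline{x}$ of $\bA_{K'}/p$. When working over $K'$, we normalize $v^{\flat}$ by $v^{\flat}(\overline{x})=1$; this only relabels the radii. If $r$ is small enough in terms of $K'$, then the following hold for all closed intervals $I\subset(0,r]$.
\begin{enumerate}
\item[(a)] The ring $\bA_{K'}^{r}$ consists of the Laurent series in $x$ over $W(k)$ which converge for $v(x)\in(0,r]$, and the two definitions of $v_{s}$ agree. Thus $\cO_{I}\subset\tB^{I}$.
\item[(b)] We have $v_{r}(x/[\overline{x}]-1)>0$, and $v_{s}(x^{p}/\varphi(x)-1)>1/2$ for $s\leq r/p$. The map $\varphi\colon\cO_{I}\to\cO_{I/p}$ is finite \'etale, with basis $1,[\varepsilon],\dots,[\varepsilon]^{p-1}$.
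\item[(c)] The element $t$ lies in $\cO_{I}$ and has simple zeros. The derivation $\nabla=\log\gamma/\log\chi(\gamma)$, for $\gamma\in G_{K'}/H_{K'}$ near $1$, equals $t\eta\theta$ for a unit $\eta$ of $\bA_{K'}^{r}$.
\end{enumerate}

\subsection{A criterion for uniform overconvergence}

\begin{dfn}\label{uniform}
A family of $\bZ_{p}$-representations of $G_{K'}$, of arbitrary ranks, is \emph{uniformly overconvergent} if there are $r,c,\epsilon>0$ and an open subgroup $G'\subset G_{K'}$ containing $H_{K'}$ with the following property. For every member $T$, the module $D^{\dagger}(T)$ has a basis $U_{T}$ which is also a basis of $T\otimes\tA^{r}$ and satisfies
\[
v_{r}(U_{T}^{\pm1})\geq-c,\qquad v_{r}(U_{T}^{-1}g(U_{T})-1)\geq\epsilon\quad(g\in G').
\]
\end{dfn}

By \eqref{convex}, we may decrease $r$ at the cost of decreasing $\epsilon$. We always assume that (a), (b) and (c) hold. For $I\subset(0,r]$, let $D_{I}(T)$ be the $\cO_{I}$-module spanned by $U_{T}$, with the valuation $v_{I}$ of coordinates. If $T$ and $T'$ vary in uniformly overconvergent families, then so does $\Hom(T',T)$.

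\begin{lem}\label{equicont}
Fix a uniformly overconvergent family, a closed interval $I\subset(0,r]$ and $\kappa>0$. There is an open subgroup $G''\supset H_{K'}$ of $G_{K'}$ such that
\[
v_{I}((g-1)z)\geq v_{I}(z)+\kappa
\]
for all members $T$, all $z\in D_{I}(T)$ and all $g\in G''$.
\end{lem}

\begin{proof}
On an open subgroup containing $H_{K'}$ we have $v_{I}(g(x)/x-1)\geq1$, so $g-1$ raises $v_{I}$ by at least $1$ on $\cO_{I}$. Together with Definition \ref{uniform} and \eqref{convex}, this proves the assertion for some $\kappa>0$. If it holds for $g$ and $\kappa$, then it holds for $g^{p}$ and $\min(\kappa+1,p\kappa)$. The $p$-th powers in an open subgroup of $G_{K'}/H_{K'}\subset\bZ_{p}^{\times}$ form an open subgroup, so we conclude by iteration.
\end{proof}

The next proposition records that the Tate--Sen proof of the Cherbonnier--Colmez theorem does not involve the rank.

\begin{prop}[cf.~\cite{CC98,BC08}]\label{tatesen}
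There is a constant $\kappa_{0}$, depending only on $p$, with the following property. Consider a family of $\bZ_{p}$-representations of $G_{K'}$. Suppose that there are $r,c>0$ and an open subgroup $G'\supset H_{K'}$ of $G_{K'}$ such that, for every member $T$, the module $T\otimes\tA^{r}$ has a basis $z$ with
\[
v_{r}(z^{\pm1})\geq-c,\qquad v_{r}(z^{-1}g(z)-1)\geq\kappa_{0}\quad(g\in G').
\]
Then the family is uniformly overconvergent.
\end{prop}

\begin{proof}
In this proof we normalize $v^{\flat}(p^{\flat})=1$. The ring $(\tA^{1},v_{1})$ satisfies the Tate--Sen conditions for any $c_{1},c_{2}>0$ and $c_{3}>1/(p-1)$, with the subrings $\Lambda_{m}=\varphi^{-m}(\bA_{K'}^{p^{-m}})$ (\cite[Proposition 4.2.1]{BC08}, \cite{Col08a}). Fix such constants with $c_{2}\geq pc_{3}$, and take $\kappa_{0}>p(c_{1}+2c_{2}+2c_{3})$. Fix $\gamma\in G'$ with $\chi(\gamma)\in1+p^{2}\bZ_{p}$ and $\chi(\gamma)\neq1$. If $m$ is large in terms of $G'$ and $\gamma$, the following hold for every $d$ (\cite[Proposition 3.2.6, Lemme 3.2.5]{BC08}).
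\begin{enumerate}
\item[(i)] Let $g\mapsto Z_{g}\in\GL_{d}(\tA^{1})$ be a continuous cocycle on $G'$ with $v_{1}(Z_{g}-1)>c_{1}+2c_{2}+2c_{3}$. There is a matrix $M$ with $v_{1}(M-1)>c_{2}+c_{3}$ such that $M^{-1}Z_{g}g(M)$ is trivial on $H_{K'}$ and takes values in $\GL_{d}(\Lambda_{m})$.
\item[(ii)] Let $B\in\GL_{d}(\tA^{1})$ be $H_{K'}$-invariant. If $\gamma(B)=Z_{1}BZ_{2}$ with $Z_{j}\in\GL_{d}(\Lambda_{m})$ and $v_{1}(Z_{j}-1)>c_{3}$, then $B\in\GL_{d}(\Lambda_{m})$.
\end{enumerate}

Choose $j\in\bZ$ with $r/p<p^{-j}\leq r$. By \eqref{convex}, statement (i) applies to the cocycle of $\varphi^{-j}(z)$. We obtain an $H_{K'}$-invariant basis $U$ of $T\otimes\tA^{1}$ with $v_{1}(U^{\pm1})\geq-c$, whose cocycle $Z_{g}=U^{-1}g(U)$ lies in $\GL_{d}(\Lambda_{m})$ and satisfies $v_{1}(Z_{g}-1)>c_{2}+c_{3}$. The matrix $B=\varphi^{-1}(U)^{-1}U$ satisfies
\[
\gamma(B)=\varphi^{-1}(Z_{\gamma})^{-1}BZ_{\gamma},
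\]
and $v_{1}(\varphi^{-1}(Z_{\gamma})-1)>c_{3}$ by \eqref{convex}. Hence $B\in\GL_{d}(\Lambda_{m+1})$ by (ii).

Therefore $U_{T}=\varphi^{m+1}(U)$ spans an $H_{K'}$-invariant \'etale $\varphi$-module over $\bA_{K'}$ whose base change to $W(\mathbf{C}^{\flat})$ is $T\otimes W(\mathbf{C}^{\flat})$. By Fontaine's equivalence, this is the $\varphi$-module of $T$. As $U_{T}$ and its inverse are overconvergent, $U_{T}$ is a basis of $D^{\dagger}(T)$. It satisfies Definition \ref{uniform} at the radius $p^{-m-1}$.
\end{proof}

\subsection{Semistable representations and their summands}

Fix a finite Galois extension $L/K$ and an integer $h\geq0$. Let $\mathcal{S}$ be the family of all $G_{L}$-stable lattices in semistable representations of $G_{L}$ with weights in $[0,h]$.

Choose a uniformizer $\pi$ of $L$, with Eisenstein polynomial $E$ over $W(k)$, and a compatible system $\pi^{\flat}$ of its $p$-power roots. Put $u=[\pi^{\flat}]$ and $\mathfrak{S}=W(k)[[u]]$. For $g\in G_{L}$, write $g(u)=[\varepsilon]^{a(g)}u$.

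Let $T'\in\mathcal{S}$ and $V'=T'[1/p]$. The space $D_{\mathrm{st}}(V')$ is contained in $V'\otimes\tB^{+}_{\mathrm{rig}}[\log u]$. Any basis of it has the form
\[
\bd=P\exp(N\log u),
\]
where $P$ has entries in $\tB^{+}_{\mathrm{rig}}$ and $N$ is, up to sign, the matrix of the monodromy operator. The Frobenius slopes lie in $[0,h]$, so $N^{h+1}=0$. The invariance of $\bd$ gives
\begin{equation}\label{galoisP}
g(P)=P\exp(-a(g)tN)\qquad(g\in G_{L}).
\end{equation}

We use the Breuil--Kisin module of $T'$ in the following matrix form (\cite[1.2.6, 2.1.5, 2.1.15]{Kis06}, \cite[Theorem 3.2.2]{Liu07b}). There is a basis $X$ of $T'\otimes W(\mathbf{C}^{\flat})$ with these properties.
\begin{itemize}
\item The matrices $X$ and $\mathfrak{t}^{h}X^{-1}$ have entries in $A_{\mathrm{inf}}$. Here $\mathfrak{t}\in A_{\mathrm{inf}}\setminus pA_{\mathrm{inf}}$ is independent of $T'$.
\item We have $\varphi(X)=XA$, where $A$ and $E(u)^{h}A^{-1}$ have entries in $\mathfrak{S}$.
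\item Let $C$ be the constant term of $A$. Let $Y$ be the unique matrix of power series on the open unit disc in $u$ with $Y(0)=1$ and $A\varphi(Y)=YC$. Then $D_{\mathrm{st}}(V')$ has a basis $\bd$ with $P=XY$ and $\varphi(\bd)=\bd C$.
\end{itemize}
We always use this basis $\bd$.

\begin{prop}\label{periods}\hfill
\begin{enumerate}
\item For each $s>0$, the numbers $v_{s}(P^{\pm1})$ and $v(N)$ are bounded below independently of $T'\in\mathcal{S}$.
\item There is a finite Galois extension $K'/K$ containing $L$ over which $\mathcal{S}$ is uniformly overconvergent.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The matrix $Y$ is the limit of
\[
Y_{m}=A\varphi(A)\cdots\varphi^{m-1}(A)\cdot\bigl(C\sigma(C)\cdots\sigma^{m-1}(C)\bigr)^{-1}.
\]
Since $v_{s}(\varphi^{j}(E(u)))\leq1$, we have $v_{s}(\varphi^{j}(A)^{-1})\geq-h$. Also $v(C^{-1})\geq-h$, and $A-C$ is divisible by $u$ in $\mathfrak{S}$. Therefore
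\[
v_{s}(Y_{m+1}-Y_{m}),\quad v_{s}(Y_{m+1}^{-1}-Y_{m}^{-1})\ \geq\ p^{m}v_{s}(u)-(m+1)h.
\]
This bounds $v_{s}(Y^{\pm1})$ below, uniformly in $T'$. The same estimate bounds the valuation of each term of the power series $Y$. Since $v_{s}(X)\geq0$ and $v_{s}(X^{-1})\geq-hv_{s}(\mathfrak{t})$, we get the bound for $P^{\pm1}$.

Fix $g\in G_{L}$ with $a(g)\neq0$. By \eqref{galoisP}, the matrix $-a(g)tN$ is the logarithm of $P^{-1}g(P)$, which is a fixed polynomial of degree $h$ in that matrix. This bounds $N$.

(2) Choose $r$ such that $\mathfrak{t}$ is a unit of $\tA^{r}$. Then $X$ is a basis of $T'\otimes\tA^{r}$, and
\[
X^{-1}g(X)-1=\bigl(Y\exp(-a(g)tN)-g(Y)\bigr)g(Y)^{-1}.
\]
The element $g(u^{j})-u^{j}$ is divisible by $([\varepsilon]^{a(g)}-1)u^{j}$ in $A_{\mathrm{inf}}$. By the bounds in (1), the valuation $v_{r}$ of the right side therefore tends to $\infty$ as $a(g)\to0$, uniformly in $T'$. So it is at least $\kappa_{0}$ for all $g$ fixing $\pi^{1/p^{j}}$, for some $j$ independent of $T'$. Let $K'$ be the Galois closure of $L(\pi^{1/p^{j}})$ over $K$, and apply Proposition \ref{tatesen}.
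\end{proof}

We fix this $K'$ from now on. We say that $T$ is a \emph{summand modulo $p^{m}$} of $T'$ if there are $\bZ_{p}$-linear maps $\alpha\colon T'\to T$ and $\beta\colon T\to T'$ which satisfy $\alpha\beta=1$ and are equivariant modulo $p^{m}$.

\begin{prop}\label{summands}
There is $m_{0}$ such that the $\bZ_{p}$-representations of $G_{K'}$ which are summands modulo $p^{m_{0}}$ of members of $\mathcal{S}$ form a uniformly overconvergent family.
\end{prop}

\begin{proof}
Let $r,c$ be as in Definition \ref{uniform} for $\mathcal{S}$, and take $m_{0}\geq\kappa_{0}+2c$. Let $T$ be a summand modulo $p^{m_{0}}$ of $T'\in\mathcal{S}$, and put $U=U_{T'}$.

The map $\beta$ identifies the $\varphi$-module of $T/pT$ with a $k((\overline{x}))$-subspace of that of $T'/pT'$. Intersecting it with the $k[[\overline{x}]]$-lattice spanned by $U$ modulo $p$ gives a direct summand of that lattice. Hence there are matrices $R,R'$ over $W(k)[[x]]$ such that $R'R\equiv1\pmod p$ and $UR$ reduces to a basis of this subspace. Put $z=\alpha(UR)$. Then
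\[
R'U^{-1}\beta z\equiv1\pmod p,\qquad v_{r}(R'U^{-1}\beta z)\geq-2c.
\]
For $s=r/(4c+2)$, inequality \eqref{convex} gives $v_{s}(R'U^{-1}\beta z-1)\geq1/2$. Thus $z$ is a basis of $T\otimes\tA^{s}$ with $v_{s}(z^{\pm1})\geq-c$.

We have
\[
g(z)-z=(g\alpha-\alpha g)(UR)+\alpha\bigl((g-1)(UR)\bigr).
\]
The first term has $v_{s}\geq m_{0}-c\geq\kappa_{0}+c$. By Lemma \ref{equicont} for $I=[s,s]$, the second term has $v_{s}\geq\kappa_{0}+c$ for $g$ in an open subgroup which contains $H_{K'}$ and is independent of $T$ and $T'$. Proposition \ref{tatesen} now applies.
\end{proof}

\subsection{The differential equation of a de Rham representation}

Fix a radius $r$ as in Definition \ref{uniform} for the family of Proposition \ref{summands}. This family contains $\mathcal{S}$. Let $T$ be a $\bZ_{p}$-representation of $G_{K}$ whose restriction to $G_{K'}$ belongs to it, and let $I\subset(0,r]$ be a closed interval.

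The matrices $U_{T}^{-1}g(U_{T})$, for $g\in G_{K}$, are invertible over $\bA_{K'}^{r}$, and $U_{T}^{-1}\varphi(U_{T})$ is invertible over $\bA_{K'}^{r/p}$. Thus $G_{K}$ acts on $D_{I}(T)$, and $\varphi^{*}D_{I}(T)=D_{I/p}(T)$. By Lemma \ref{equicont}, the operator $\nabla$ acts on $D_{I}(T)$. It commutes with $\varphi$ and with $G_{K}$. We put $\theta=(t\eta)^{-1}\nabla$ on $D_{I}(T)[1/t]$.

\begin{lem}[cf.~{\cite[\S5]{Ber02}}]\label{ndr}
Suppose that $T[1/p]$ is de Rham with weights in $[0,h]$. Then $D_{I}(T)[1/t]$ has a unique $\theta$-stable $\cO_{I}$-lattice $\cN_{I}(T)$. It is stable under $G_{K}$, and
\[
t^{h}D_{I}(T)\subset\cN_{I}(T)\subset D_{I}(T),\qquad\varphi^{*}\cN_{I}(T)=\cN_{I/p}(T).
\]
\end{lem}

\begin{proof}
After completion at a zero of $t$, a $\theta$-stable lattice is spanned by the horizontal sections. This gives uniqueness, and hence the compatibility with $G_{K}$ and $\varphi$. Existence and the two inclusions amount to the following local statement: at each zero of $t$, the formal horizontal sections span a lattice lying between the completions of $t^{h}D_{I}(T)$ and $D_{I}(T)$.

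For $I$ close to $0$, the required lattice is Berger's module $\mathbf{N}_{\mathrm{dR}}(T[1/p])$. The local statement descends along the finite \'etale surjection $\varphi^{m}$ from the annulus $I/p^{m}$ to the annulus $I$. So it holds for all $I\subset(0,r]$.
\end{proof}

Let $\nu=v^{\flat}(\pi^{\flat})\in\bQ$. By (b), the element $\ell=\log u-\nu\log x$ lies in $\tB^{I}$ for every $I\subset(0,r]$. Here, as usual, logarithms of Teichm\"uller lifts from $k^{\times}$ are zero. For $g\in G_{K}$, put $\lambda_{g}=\log(g(x)/x)$. For a closed interval $I\subset(0,r)$, the elements $\lambda_{g}$ form a bounded subset of $\cO_{I}$, by the compactness of $G_{K}$.

\begin{lem}\label{basis}
Let $T'$ be a $\bZ_{p}$-representation of $G_{K}$ whose restriction to $G_{L}$ lies in $\mathcal{S}$. Put $N'=-\nu N$ and
\[
e=\bd\exp(N'\log x)=P\exp(N\ell).
\]
Then $e$ is a basis of $\cN_{I}(T')$ for every closed interval $I\subset(0,r)$. We have
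\[
\theta e=eN',\qquad g(e)=e\exp(N'\lambda_{g})\tau'(g)\quad(g\in G_{K}),
\]
where $\tau'(g)$ is the matrix of $g$ on $\bd$. For each $s\in(0,r)$, the numbers $v_{s}(e^{\pm1})$ and $v(\tau'(g))$ are bounded below independently of $T'$ and $g$.
\end{lem}

\begin{proof}
Let $\mathcal{R}$ be the Robba ring in $x$. For a $\bZ_{p}$-representation $T$ of $G_{K'}$, Berger proves that
\begin{equation}\label{berger}
D_{\mathrm{st}}(T[1/p])=\bigl(D^{\dagger}(T)\otimes\mathcal{R}[\log x,1/t]\bigr)^{G_{K'}},
\end{equation}
and that in the semistable case a basis of the left side is a basis of $D^{\dagger}(T)\otimes\mathcal{R}[\log x,1/t]$ (\cite[Th\'eor\`eme 3.6, Proposition 3.7]{Ber02}). Thus $\theta\bd=0$, and $e$ is a basis of $D^{\dagger}(T')\otimes\mathcal{R}[1/t]$ with $\theta e=eN'$. By uniqueness, $e$ is a basis of $\cN_{I}(T')$ for $I$ close to $0$.

The matrix $Z=U_{T'}^{-1}e$ therefore has entries in $\mathcal{R}$, and it satisfies
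\[
U_{T'}^{-1}\varphi(U_{T'})\cdot\varphi(Z)=Z\cdot\exp\bigl(p^{-1}N'\log(\varphi(x)/x^{p})\bigr)C.
\]
The matrices multiplying $\varphi(Z)$ and $Z$ are invertible on $(0,r/p]$. If $Z$ converges on $(0,s]$ with $s\leq r/p$, then so does $\varphi(Z)$, and hence $Z$ converges on $(0,ps]$ by (b). Thus $Z$ converges on $(0,r]$, and the equality $e=U_{T'}Z$ holds there by analytic continuation. The same equation shows that the zero set of $\det Z$ is stable under inverse image by $\varphi$. So it is contained in the zero set of $t$, since this is true close to $0$. By uniqueness again, $e$ is a basis of $\cN_{I}(T')$.

The formula for $g(e)$ holds because $\tau'(g)$ commutes with $N'$. The bound for $e^{\pm1}$ follows from Proposition \ref{periods}(1) and $N^{h+1}=0$. The bound for $\tau'(g)$ then follows from the formula for $g(e)$, since $g$ preserves $v_{s}$.
\end{proof}

\section{Congruences and inertial types}

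\begin{lem}\label{split}
Let $T$ and $T'$ be $\bZ_{p}$-representations of $G_{K}$ such that $T/p^{2m}T$ is a subquotient of $T'$. Then $T$ is a summand modulo $p^{m}$ of a stable lattice in a subrepresentation of $T'[1/p]$.
\end{lem}

\begin{proof}
After replacing $T'$ by a stable submodule, there is an equivariant surjection $T'\to T/p^{2m}T$. Lift it to a linear surjection $T'\to T$, and split this as $T'=T_{0}\oplus T$. For $g\in G_{K}$, the component $T_{0}\to T$ of $g$ is divisible by $p^{2m}$, and the component $T\to T$ agrees modulo $p^{2m}$ with the given action. Hence the lattice $p^{-m}T_{0}\oplus T$ is stable, and on it both off-diagonal components of $g$ are divisible by $p^{m}$.
\end{proof}

\begin{thm}\label{main}
Let $L/K$ be a finite Galois extension and $h\geq0$. There is an integer $n$ with the following property. Let $T$ and $T'$ be stable lattices in de Rham representations $V$ and $V'$ of $G_{K}$ whose weights lie in a common interval of length $h$. Suppose that $V'$ is semistable over $L$ and that $T/p^{n}T$ is a subquotient of $T'$ as an $I_{K}$-module. Then $V$ is semistable over $L$, and $\tau(V)$ embeds in $\tau(V')$.
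\end{thm}

\begin{proof}
The statement depends only on the restrictions to $I_{K}$, so we may assume that $k$ is algebraically closed. After twisting by a power of $\chi$, we may assume that the weights lie in $[0,h]$.

Suppose that no $n$ works. By Lemma \ref{split}, there is a sequence of pairs $(T_{i},T'_{i})$ for which the conclusion fails, with $T'_{i}|_{G_{L}}\in\mathcal{S}$, and with maps $\alpha_{i},\beta_{i}$ making $T_{i}$ a summand of $T'_{i}$ modulo $p^{m_{i}}$, where $m_{i}\to\infty$. We omit the index $i$ and discard finitely many terms whenever necessary. By Proposition \ref{summands}, Section 3.4 applies to $T$ and $T'$. Choose $a>0$ such that $b=2pa$ satisfies $3b<r$, and put
\[
I=[a,b],\qquad I_{1}=[a/2,2b],\qquad I_{0}=[a/3,3b].
\]

For a fixed $s\in I_{0}$, we measure vectors and linear maps by $v_{s}$ of their matrices in $\bZ_{p}$-bases of $T$ and $T'$. The group $G_{K}$ acts by isometries. The bases $U_{T}$, $U_{T'}$ and the basis $e$ of Lemma \ref{basis} are bounded at $s$, together with their inverses. So they give the same notions of bounded and negligible sequences. A sequence of matrices with entries in $\cO_{J}$ is bounded or negligible on an interval $J$ if it is so at the two endpoints. All estimates involving $g\in G_{K}$ below are uniform in $g$.

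\smallskip
\emph{Step 1. There are linear maps $\alpha_{2}\colon\cN_{I_{0}}(T')\to\cN_{I_{0}}(T)$ and $\beta_{2}\colon\cN_{I_{0}}(T)\to\cN_{I_{0}}(T')$ such that, at every $s\in I_{0}$,}
\begin{equation}\label{maps}
\alpha_{2}\approx\alpha,\qquad\beta_{2}\approx\beta,\qquad\theta\alpha_{2}\approx0,\qquad\theta\beta_{2}\approx0.
\end{equation}

The matrix $U_{T}^{-1}\alpha U_{T'}$ has entries in $\tA^{r}$ with $v_{r}\geq-2c$. Since $\alpha$ is equivariant modulo $p^{m}$, these entries lie in $\bA_{K'}$ modulo $p^{m}$. We approximate them one $p$-adic digit at a time. Let $z\in p^{j}\tA^{r}$, with $j<m$, lie in $\bA_{K'}$ modulo $p^{m}$. If the reduction of $z/p^{j}$ is nonzero, it is an element of $k((\overline{x}))$ whose order $\mu$ satisfies $j+r\mu\geq v_{r}(z)$. Lift it to $z'\in x^{\mu}W(k)[[x]]$. Then $v_{r}(p^{j}z')\geq v_{r}(z)$ and $z-p^{j}z'\in p^{j+1}\tA^{r}$.

Repeating this, we find a matrix over $\bA_{K'}^{r}$ with $v_{r}\geq-2c$ which is congruent to $U_{T}^{-1}\alpha U_{T'}$ modulo $p^{m}$. It defines an element $\alpha_{1}\in D_{I_{0}}(\Hom(T',T))$, and \eqref{convex} shows that $\alpha_{1}\approx\alpha$ at every $s\in I_{0}$. Consequently $(g-1)\alpha_{1}\approx0$.

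Apply Lemma \ref{equicont} to $\Hom(T',T)$ with $\kappa=2$, and fix $\gamma\in G''$ with $\chi(\gamma)$ of infinite order. The logarithm series writes $\nabla$ as the composite of $\gamma-1$ with an operator bounded independently of $i$. Hence $\nabla^{j}\alpha_{1}\approx0$ for each $j\geq1$. Put
\[
\alpha_{2}=\prod_{j=1}^{h}\Bigl(1+\frac{\nabla}{j}\Bigr)\alpha_{1}.
\]
Then $\alpha_{2}\approx\alpha$ and $\nabla\alpha_{2}\approx0$. As $t\eta$ is independent of $i$, we also get $\theta\alpha_{2}\approx0$ at every $s\in I_{0}$.

Let $\mathcal{H}=\Hom(\cN_{I_{0}}(T'),\cN_{I_{0}}(T))$. Lemma \ref{ndr} gives $\alpha_{1}\in t^{-h}\mathcal{H}$. Since $\nabla t=t$ and $\nabla\mathcal{H}\subset t\mathcal{H}$, the operator $\nabla+j$ maps $t^{-j}\mathcal{H}$ into $t^{-j+1}\mathcal{H}$. Hence $\alpha_{2}\in\mathcal{H}$. The construction of $\beta_{2}$ is the same.

\smallskip
\emph{Step 2. We construct a basis of $\cN_{I_{1}}(T)$ with an almost constant connection matrix.}

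Let $Q$ be the matrix of $\beta_{2}\alpha_{2}$ in the basis $e$. It has entries in $\cO_{I_{0}}$. By \eqref{maps} and $\alpha\beta=1$, it is bounded, and on $I_{0}$ we have
\[
Q^{2}\approx Q,\qquad\theta Q+N'Q-QN'\approx0.
\]
Let $Q_{0}$ be its constant term. Lemma \ref{constant} gives $Q\approx Q_{0}$ on $I_{1}$. Hence $Q_{0}^{2}\approx Q_{0}$ and $N'Q_{0}\approx Q_{0}N'$. By Lemma \ref{idempotent}, there are bounded matrices $R,R'$ over $F$ with $R'R=1$ and $RR'\approx Q_{0}$. Put
\[
f=\alpha_{2}(e)R,\qquad\psi=R'e^{-1}\beta_{2}.
\]
Thus $f$ is a tuple of elements of $\cN_{I_{1}}(T)$, and $\psi$ is a tuple of linear forms on this module. We have $\psi f=R'QR\approx1$ on $I_{1}$, so $\psi f$ is invertible over $\cO_{I_{1}}$. At every $s\in I_{1}$ we have $f\psi\approx(\alpha_{2}\beta_{2})^{2}\approx1$, so $\psi$ is injective. Therefore $f$ is a basis of $\cN_{I_{1}}(T)$, and $f^{\pm1}$ is bounded at every $s\in I_{1}$. Moreover,
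\begin{equation}\label{image}
\alpha_{2}(e)\approx\alpha_{2}(e)Q\approx fR'.
\end{equation}

Put $N_{0}=R'N'R$. Since $RR'$ commutes with $N'$ up to a negligible matrix, we have $R'N'\approx N_{0}R'$ and $N_{0}^{h+1}\approx0$. Define $G$ by $\theta f=fG$. From \eqref{maps}, \eqref{image} and Lemma \ref{basis}, we obtain on $I_{1}$
\begin{equation}\label{almost}
G\approx N_{0},\qquad f^{-1}g(f)\approx\Bigl(\sum_{j=0}^{h}\frac{(N_{0}\lambda_{g})^{j}}{j!}\Bigr)R'\tau'(g)R.
\end{equation}

Let $d$ be the rank of $T$. The lattice $\sum_{j=0}^{h}(p^{-3}N_{0})^{j}W(k)^{d}$ is stable under $p^{-3}N_{0}$, because $N_{0}^{h+1}\approx0$. A basis matrix $S$ of this lattice is bounded, and $S^{-1}$ is integral. Replacing $f,R,R'$ by $fS,RS,S^{-1}R'$, we may assume that $v(N_{0})\geq3$. Then $v(G)\geq3$ on $I_{1}$.

\smallskip
\emph{Step 3. We make the connection matrix constant.}

Put $J=[a/2,2b/p]$. By Lemma \ref{ndr}, the matrix $f^{-1}\varphi(f)$ is invertible over $\cO_{J}$. It and its inverse are bounded, since $f^{\pm1}$ is bounded at $s$ and at $ps$ for $s\in J$. We pass from $\varphi$ to $\varphi_{0}$ by the usual Taylor isomorphism (cf.~\cite[\S17.3]{Ked10}):
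\[
\Phi(z)=\sum_{j\geq0}\Bigl(\frac{x^{p}}{\varphi(x)}-1\Bigr)^{j}\varphi\Bigl(\binom{\theta}{j}z\Bigr).
\]
The series converges by (b) and Lemma \ref{taylor}. The same lemma shows that $\Phi(f)=\varphi(f)Z$ with $v_{J}(Z-1)\geq2$. Thus $\Phi$ makes $\cN_{I_{1}}(T)$ a Frobenius module, and the matrix $A=f^{-1}\Phi(f)$ is bounded with bounded inverse.

By \eqref{horizontal} and \eqref{almost}, we have $\theta A+N_{0}A-pA\sigma(N_{0})\approx0$ on $J$. Lemma \ref{constant} shows that $A\approx A_{0}$ on $[a,b/p]$, where $A_{0}$ is the constant term. In particular, $A_{0}^{\pm1}$ is bounded. Theorem \ref{rigidity} now applies on $I$, with constants independent of $i$. We obtain a basis $y=fB$ of $\cN_{I}(T)$ and a constant nilpotent matrix $N_{1}$ such that
\begin{equation}\label{final}
B\approx1,\qquad\theta y=yN_{1},\qquad N_{1}\approx N_{0}.
\end{equation}

\smallskip
\emph{Step 4. We determine the inertial type.}

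The tuple $\bd_{V}=y\exp(-N_{1}\log x)$ is an $F$-basis of the kernel of $\nabla$ on $\cN_{I}(T)[\log x]$. The group $G_{K}$ acts on this kernel, by matrices $\tau(g)$. This action is trivial on $H_{K'}$ and has derivative zero, so it has finite image.

The tuple $\varphi(\bd_{V})$ is a horizontal basis on $I/p$. On $I\cap(I/p)$, it differs from $\bd_{V}$ by a constant invertible matrix. Hence $\bd_{V}$ extends to $I\cup(I/p)$, and by iteration to $(0,b]$. Applying \eqref{berger} over $K'(\mu_{p^{j}})$ for large $j$, we see that $\bd_{V}$ is a basis of $D_{\mathrm{pst}}(V)$. Thus $\tau$ is the inertial type of $V$. Moreover, $N_{1}$ is a multiple of the monodromy operator, so $N_{1}^{h+1}=0$.

We have $g(y)=y\exp(N_{1}\lambda_{g})\tau(g)$. Comparing this with \eqref{almost} and \eqref{final} gives
\begin{equation}\label{types}
\tau(g)\approx R'\tau'(g)R\qquad(g\in G_{K}).
\end{equation}
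For $g\in G_{L}$, the right side equals $1$. Hence, for large $i$, the finite group $\tau(G_{L})$ lies in $1+p^{2}M_{d}(W(k))$. This group is torsion-free for every $d$. So $\tau(G_{L})=1$, and $V$ is semistable over $L$.

Both types now factor through $\Delta=\Gal(L/K)$. The matrix
\[
\Xi=\frac{1}{|\Delta|}\sum_{g\in\Delta}\tau'(g)R\,\tau(g)^{-1}
\]
intertwines $\tau$ with $\tau'$. As $|\Delta|$ is fixed, \eqref{types} gives $R'\Xi\approx1$. Hence $\Xi$ is injective for large $i$. This contradicts the choice of the sequence.
\end{proof}

\section{Application to abelian varieties}

We give $\mathrm{Spec}(\cO_{K})$ its standard log structure. A \emph{log finite flat group scheme} is an object of Kato's category $(\mathrm{fin}/\cO_{K})_{d}$ in \cite{Kat23}; both it and its Cartier dual are representable. This category contains the commutative finite flat group schemes over $\cO_{K}$.

\begin{thm}\label{abelian}
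There is an integer $n(K)$ such that, for every $n\geq n(K)$ and every abelian variety $A$ over $K$, the following hold.
\begin{enumerate}
\item $A$ is semistable if and only if $A[p^{n}]$ extends to a log finite flat group scheme over $\cO_{K}$.
\item If $A[p^{n}](\overline{K})$ is a subquotient of $T_{p}B$ for a semistable abelian variety $B$ over $K$, then $A$ is semistable.
\item If $A$ has potentially good reduction, then it has good reduction if and only if $A[p^{n}]$ extends to a finite flat group scheme over $\cO_{K}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $n(K)$ be the integer of Theorem \ref{main} for $L=K$ and $h=1$. The ``only if'' part of (1) is known (\cite[\S4]{Kat23}, \cite{BWZ23}), and that of (3) is clear. For the remaining assertions, we may assume that $k$ is algebraically closed.

We first prove (2). Theorem \ref{main} shows that $V_{p}A$ is semistable. It is known that this implies the semistability of $A$ (cf.~\cite{CI99}), and we recall the reason. Let $A$ become semistable over a finite Galois extension $L'/K$, and let $\mathcal{G}$ be the identity component of the special fiber of its N\'eron model over $\cO_{L'}$. The group $\Gal(L'/K)$ acts on the semi-abelian variety $\mathcal{G}$. The rational Dieudonn\'e module of $\mathcal{G}[p^{\infty}]$ is, equivariantly, the crystalline module of the finite part of $V_{p}A$. The action on it is therefore trivial, and hence so is the action on $\mathcal{G}$. For a prime $l\neq p$, it follows that $G_{K}$ acts trivially on the finite part $V_{l}\mathcal{G}$ of $V_{l}A$. A polarization identifies the quotient with the dual of the toric part, which lies in the finite part. Thus $G_{K}$ acts unipotently on $V_{l}A$, and $A$ is semistable by \cite[IX, 3.5]{SGA7}.

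Next, let $H$ be a log finite flat group scheme extending $A[p^{n}]$, killed by $p^{m}$. It is an extension of a constant group $H^{\mathrm{et}}$ by a connected finite flat group scheme $H^{0}$. Let $\mathcal{E}$ be a Tate curve whose parameter is a uniformizer of $K$. By Kato's classification (\cite[Theorem 3.1]{Kat23}, see also \cite[\S3]{WZ24}), the extension $H_{K}$ is the Baer sum of two extensions. One is the generic fiber of a finite flat group scheme $H'$. The other is the pushout of $H^{\mathrm{et}}\otimes\mathcal{E}[p^{m}]$ along a map $H^{\mathrm{et}}\otimes\mu_{p^{m}}\to H^{0}$. Hence $H_{K}$ is a subquotient of
\[
H'_{K}\oplus H^{0}_{K}\oplus\mathcal{E}[p^{m}]^{\oplus j}
\]
for some $j$. By Raynaud's theorem \cite[Th\'eor\`eme 3.1.1]{BBM82}, the group scheme $H'\oplus H^{0}$ embeds in an abelian scheme over $\cO_{K}$. So (2) applies, and this proves (1).

Finally, (3) follows from (1), because a semistable abelian variety with potentially good reduction has good reduction.
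\end{proof}

\begin{cor}
Let $\mathbf{F}$ be a number field and $p$ be a prime. There is an integer $n$ such that any two abelian varieties $A,B$ over $\mathbf{F}$ with $A[p^{n}]\cong B[p^{n}]$ have the same places of semistable reduction.
\end{cor}

\begin{proof}
Take $n\geq3$ with $n\geq n(\mathbf{F}_{\mathfrak{p}})$ for all $\mathfrak{p}\mid p$. At these places, use Theorem \ref{abelian}(2). Suppose that $B$ is semistable at a place not above $p$, and let $g$ lie in the inertia group there. Then $(g-1)^{2}\equiv0\pmod{p^{n}}$ on $T_{p}A$. The eigenvalues of $g$ are roots of unity $\zeta$ with $v(\zeta-1)\geq n/2>1$, so they equal $1$. Hence $A$ is semistable at this place. We conclude by symmetry.
\end{proof}

\begin{rem}\label{sharp}
Let $p$ be odd. The following examples show that the level must depend on $K$ and on $h$.
\begin{enumerate}
\item Let $F=W(\overline{\mathbb{F}}_{p})[1/p]$, and let $K$ be the subfield of index $2$ in $F(\mu_{p^{n}})$ containing $F$. On $G_{K}$, the character $\chi$ is congruent modulo $p^{n}$ to a ramified quadratic character. Twist the canonical lift of an ordinary elliptic curve by this character. The resulting curve $A$ has additive reduction, but $A[p^{n}]\cong\mu_{p^{n}}\oplus\bZ/p^{n}$. Thus $n(K)>n$, while $K$ has absolute ramification index $(p-1)p^{n-1}/2$.
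\item Let $\omega$ be the Teichm\"uller lift of $\chi$ modulo $p$. The character $\omega^{-1}\chi^{p^{m}}$ of $G_{\bQ_{p}}$ is de Rham and trivial modulo $p^{m+1}$, but it is not semistable. Thus $n(\bQ_{p}/\bQ_{p},p^{m})>m+1$.
\end{enumerate}
\end{rem}

\appendix
\section{Some lemmas on matrices}

\begin{lem}\label{taylor}
Let $G,G'$ be square matrices over $\cO_{I}$ with $v(G),v(G')\geq1$. As operators on column vectors,
\[
\binom{\theta+G}{j}\qquad\text{and}\qquad\binom{\theta+G}{j}-\binom{\theta+G'}{j}
\]
have valuation at least $-\frac{j}{p(p-1)}$ and $v(G-G')-1-\frac{j}{p(p-1)}$ respectively.
\end{lem}

\begin{proof}
Cut the product $\prod_{i=0}^{j-1}(\theta+G-i)$ into $\lfloor j/p\rfloor$ blocks of $p$ consecutive factors and a remainder. Each factor has valuation at least $0$. Modulo $p$, a block acts on $x^{m}$ by a product of $p$ consecutive integers, so it has valuation at least $1$. The first bound follows from
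\[
v(j!)\leq\lfloor j/p\rfloor+\frac{j}{p(p-1)}.
\]
For the second, replace $G$ by $G'$ in one factor at a time. Each term of the resulting sum contains a factor $G-G'$, and all blocks except at most one still have valuation at least $1$.
\end{proof}

\begin{lem}\label{factor}
Let $Z$ be a square matrix over $\cO_{I}$ with $v(Z-1)>0$. There is a matrix $\Omega=\Omega^{-}$ with $v(\Omega)\geq w(Z)$ such that $Z(1+\Omega)$ has no polar part.
\end{lem}

\begin{proof}
The condition reads $\Omega=-Z^{-}-((Z-1)\Omega)^{-}$. The right side is a contraction of the complete space of matrices $\Omega=\Omega^{-}$ with $v(\Omega)\geq w(Z)$.
\end{proof}

The last two lemmas concern sequences of matrices of varying size.

\begin{lem}\label{constant}
Let $X=\sum X_{j}x^{j}$ be a bounded sequence of matrices over $\cO_{I}$. Let $N_{1},N_{2}$ be bounded sequences of matrices over $F$ with $N_{1}^{h+1}\approx0$ and $N_{2}^{h+1}\approx0$. Suppose that $\theta X+N_{1}X-XN_{2}\approx0$ on $I$. Then $X\approx X_{0}$ on every closed interval $I'$ in the interior of $I$.
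\end{lem}

\begin{proof}
The operator $D(Z)=N_{1}Z-ZN_{2}$ is bounded, and $D^{2h+1}$ is negligible. For fixed $j\neq0$, the sequence $X_{j}$ is bounded and $(j+D)X_{j}\approx0$. Since $j+D$ divides $j^{2h+1}+D^{2h+1}$, we get $X_{j}\approx0$. Let $\rho>0$ be the distance from $I'$ to the endpoints of $I$. The sum of the terms with $|j|\geq j_{0}$ has $v_{I'}\geq v_{I}(X)+\rho j_{0}$. As $j_{0}$ is arbitrary, the assertion follows.
\end{proof}

\begin{lem}\label{idempotent}
Let $Q$ be a bounded sequence of square matrices over $F$ with $Q^{2}\approx Q$. After discarding finitely many terms, there are bounded sequences $R,R'$ with $R'R=1$ and $RR'\approx Q$.
\end{lem}

\begin{proof}
For a square matrix $Z$, put $Z'=3Z^{2}-2Z^{3}$ and $D=Z^{2}-Z$. Then
\[
Z'-Z=(1-2Z)D,\qquad Z'^{2}-Z'=(4D-3)D^{2}.
\]
Iterating from $Z=Q$ therefore gives an idempotent $Q_{1}\approx Q$. Let the columns of $R$ be a basis of the lattice of integral vectors in the image of $Q_{1}$, and define $R'$ by $Q_{1}=RR'$. Then $R'R=1$. The matrix $R$ is integral and has an integral left inverse, so $R'$ is bounded.
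\end{proof}

\end{document}
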